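\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\calP}{\mathcal{P}}
\DeclareMathOperator{\M}{M}

\begin{document}
\title{A density finite products theorem for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend the density finite sums theorem of Kra, Moreira, Richter, and Robertson to finitely generated nilpotent groups, determine all countable nilpotent groups in which it holds, and show that it fails in a torsion-free polycyclic group.
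The main tool is a nilpotent group of substitutions acting on word maps, to which we apply PET induction and the nilpotent Szemer\'edi theorem.
\end{abstract}
\maketitle

\section{Introduction}
By Hindman's theorem \cite{Hin74}, one cell of any finite partition of the natural numbers contains all finite sums of an infinite sequence.
An example of Straus shows that a set of positive density need not contain even a translate of such a configuration, and Erd\H{o}s asked what remains true if the number of summands is bounded.
Moreira, Richter, and Robertson \cite{MRR19} found a sum of two infinite sets in every set of positive density.
Together with Kra they went on to find a translate of all sums of two distinct terms of an infinite sequence \cite{KMRR24}, and then of all sums of at most $k$ distinct terms \cite{KMRR25b}.
The last result is known as the \emph{density finite sums theorem}.

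The same authors have raised the problem of extending these results to other amenable groups \cite[\S5]{KMRR25a}.
Say that a countably infinite amenable group $G$ has the \emph{finite products property of order $k$} if for every set $A\subset G$ with positive upper density along some left F\o{}lner sequence there are $t\in G$ and distinct elements $b_{1},b_{2},\ldots\in G$ such that
\begin{equation}
\label{eq:FP}
t\,b_{i_{1}}\cdots b_{i_{j}}\in A
\quad\text{whenever}\quad
1\leq j\leq k \text{ and } i_{1}<\dots<i_{j}.
\end{equation}
For products of two terms, Charamaras and Mountakis \cite{CM25} obtained a positive answer in a class of groups that includes the finitely generated virtually nilpotent ones, and Ackelsberg \cite{Ack26} gave abelian counterexamples.
Sums of any number of terms in abelian groups have recently been treated by Ackelsberg, Jamneshan, and Shalom \cite{AJS26}.
As far as we know, the case $k\geq 3$ has remained open for non-commutative nilpotent groups such as the discrete Heisenberg group.
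We settle it.

\begin{theorem}
\label{thm:intro}
Every infinite finitely generated virtually nilpotent group has the finite products property of every order.
\end{theorem}

Nilpotency cannot be weakened to solvability: the property of order $2$ fails in a torsion-free group of the form $\Z^{2}\rtimes\Z$ (Corollary~\ref{cor:sol}).
Finite generation, on the other hand, can be replaced by a necessary and sufficient condition.
Write $G^{(M)}$ for the subgroup generated by all $M$-th powers in $G$.

\begin{theorem}
\label{thm:main}
A countably infinite nilpotent group $G$ has the finite products property of every order if and only if $G/[G,G]G^{(p)}$ is finite for every prime $p$.
\end{theorem}

This covers, for instance, unitriangular matrix groups over $\mathbb{Q}$ and over $\Z[1/2]$.

We follow the strategy of \cite{KMRR25b}, which is to construct a \emph{progressive} measure from the distribution of progressions $(bz,b^{2}z,\dots,b^{k}z)$ in a structured factor.
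For abelian $G$ the tuples $(b,b^{2},\dots,b^{k})$ form a group that preserves this distribution.
In the nilpotent case this invariance is lost.
Our substitute comes from Zorin-Kranich's proof of the nilpotent IP polynomial Szemer\'edi theorem \cite{ZK14}.
There, building on work of Leibman, polynomial maps are organized into a nilpotent group, and a recurrence theorem is applied to that group in place of $G$.
We use a nilpotent group of \emph{substitutions} in the variable $b$.
It contains enough elements to extract the roots $(u^{M}b^{j})^{1/j}$.
PET induction in this group shows that the nilspace factors of Candela and Szegedy \cite{CS23} are characteristic for averages along words (Theorem~\ref{thm:char}), and multiple recurrence for this group yields the required positivity (Proposition~\ref{prop:pos}).

Throughout the article F\o{}lner sequences and invariant means are left ones, and $G$ acts on spaces from the left.
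Functions are real-valued except in the proof of Theorem~\ref{thm:ue}.

\tableofcontents

\section{Polynomial maps and substitutions}
This section contains the algebraic part of the argument.

\subsection{Cubes and polynomial maps}
A \emph{prefiltration} $G_{\bullet}$ is a decreasing sequence of groups $G_{0}\geq G_{1}\geq\dots$ that is eventually trivial and satisfies $[G_{i},G_{j}]\subset G_{i+j}$.
It is a \emph{filtration} if $G_{0}=G_{1}$.
The shifted prefiltration $(G_{i+l})_{i}$ is denoted by $G_{\bullet+l}$.
Unless stated otherwise, a nilpotent group $G$ carries its lower central series $G_{0}=G$, $G_{i}=\gamma_{i}(G)$.

The \emph{cube group} $C^{d}(G_{\bullet})\leq G_{0}^{\{0,1\}^{d}}$ is generated by the tuples that equal some $g\in G_{i}$ on a face of codimension $i$ and equal $1$ elsewhere.
We use the following standard facts, see \cite[Appendix B]{GTZ12} and \cite{Can17}.
Cubes remain cubes if one permutes the $d$ directions, restricts to a face, or adds a dummy direction.
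The group $C^{d}(G_{\bullet+1})$ is normal in $C^{d}(G_{\bullet})$, and
\begin{equation}
\label{eq:cube}
C^{d+1}(G_{\bullet})=\{(q,q')\in C^{d}(G_{\bullet})^{2} : q^{-1}q'\in C^{d}(G_{\bullet+1})\}.
\end{equation}
It follows by induction that the cubes with all vertices in a subgroup $G'$ are exactly the elements of $C^{d}(G'\cap G_{\bullet})$.

We need the polynomial maps and weight vectors of \cite[\S2, \S3.1]{ZK14} in a form adapted to cubes.
The description of polynomials as cube-preserving maps is taken from \cite[Appendix B]{GTZ12}.

\begin{definition}
Let $\Gamma_{\bullet}$ and $T_{\bullet}$ be filtrations.
Denote by $\calP^{m}_{l}$ the set of maps $P\colon C^{m}(\Gamma_{\bullet})\to T_{0}$ such that
\[
\big(P(q(\cdot,\omega))\big)_{\omega\in\{0,1\}^{d}}\in C^{d}(T_{\bullet+l})
\quad\text{for all } d\geq 0 \text{ and } q\in C^{m+d}(\Gamma_{\bullet}).
\]
\end{definition}
Each $\calP^{m}_{l}$ is a group under pointwise operations, $\calP^{m}_{l+1}$ is normal in it, and it is trivial whenever $T_{l}$ is.
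The \emph{level} of a non-trivial $P\in\calP^{m}_{0}$ is the largest $l$ with $P\in\calP^{m}_{l}$.
Two maps of level $l$ are \emph{equivalent} if they agree modulo $\calP^{m}_{l+1}$.
The \emph{weight vector} of a finite family lists, for $l=0,1,\dots$, the number of classes of its non-trivial members of level $l$.
Weight vectors are well-ordered lexicographically, low levels being the most significant.

For $\epsilon\in\{0,1\}$ define $P^{\epsilon}$ on $C^{m+1}(\Gamma_{\bullet})$ by $P^{\epsilon}(q)=P(q(\cdot,\epsilon))$.

\begin{lemma}
\label{lem:weight}
Let $(P_{j})_{j}$ be a finite family in $\calP^{m}_{0}$.
\begin{enumerate}
\item The family $(P_{j}^{\epsilon})_{j,\epsilon}$ lies in $\calP^{m+1}_{0}$ and has the same weight vector.
\item If $P_{*}$ is a non-trivial member of maximal level, then $(P_{*}^{-1}P_{j})_{j}$ has a smaller weight vector.
\end{enumerate}
\end{lemma}
\begin{proof}
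If $P\in\calP^{m}_{l}$, then \eqref{eq:cube} for $T_{\bullet+l}$ gives $P^{\epsilon}\in\calP^{m+1}_{l}$ and $(P^{0})^{-1}P^{1}\in\calP^{m+1}_{l+1}$.
Conversely, $P^{\epsilon}\in\calP^{m+1}_{l}$ implies $P\in\calP^{m}_{l}$, as one sees on cubes whose direction $m+1$ is a dummy.
Thus $P\mapsto P^{\epsilon}$ preserves levels, equivalence, and inequivalence, and $P^{0}$ is equivalent to $P^{1}$.
This proves (1).

Let $l$ be the level of $P_{*}$.
Multiplication by $P_{*}^{-1}$ fixes each class of level below $l$.
It sends the class of $P_{*}$ into $\calP^{m}_{l+1}$ and the other classes of level $l$ to classes of level $l$.
This proves (2).
\end{proof}

\subsection{Substitutions}
Fix $c\geq 1$ and a countable nilpotent group $G$ of class at most $c$.
Let $F_{n}$ be the free nilpotent group of class $c$ on letters $b_{1},\dots,b_{n}$.
Its elements are called \emph{words}, and a word is \emph{non-degenerate} if its image in the abelianization $\Z^{n}$ is non-zero.
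The group of words with constants is
\[
G[n]=(G*F_{n})/\gamma_{c+1}(G*F_{n}).
\]
We identify a point $b\in G^{n}$ with the evaluation homomorphism $G[n]\to G$, $w\mapsto w(b)$.

\begin{definition}
A \emph{substitution} is an endomorphism $\tau$ of $G[n]$ that fixes $G$ pointwise and satisfies $\tau(b_{l})\in b_{l}\,G\,\gamma_{2}(G[n])$ for every $l$.
\end{definition}
Any choice of such images $\tau(b_{l})$ defines a substitution.
Substitutions act on $G^{n}$ by $b\mapsto b\circ\tau$, and all left and right translations of $G^{n}$ arise in this way.

\begin{lemma}
\label{lem:subst}
The substitutions form a countable nilpotent group.
In particular, there is a mean on $G^{n}$ that is invariant under all of them.
\end{lemma}
\begin{proof}
The abelianization of $G[n]$ is $V=G^{\mathrm{ab}}\oplus\Z^{n}$, and substitutions act trivially on $G^{\mathrm{ab}}$ and on $V/G^{\mathrm{ab}}$.
Filter $V^{\otimes i}$ by the number of tensor factors taken from $G^{\mathrm{ab}}$.
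Substitutions act trivially on the successive quotients.
Since $\gamma_{i}(G[n])/\gamma_{i+1}(G[n])$ is an equivariant quotient of $V^{\otimes i}$, we obtain a finite central series of $G[n]$ on all of whose factors every substitution acts trivially.
Hence substitutions are bijective, and their inverses are substitutions.
A group of automorphisms that acts trivially on the factors of a finite normal series is nilpotent by Kaluzhnin's theorem \cite[\S16]{KM79}.
The last assertion follows from amenability.
\end{proof}

The next lemma is a version of Mal'cev's extraction of roots.

\begin{lemma}
\label{lem:root}
For every non-degenerate $w\in F_{n}$ there is $M\geq 1$ such that for every $g\in G^{(M)}$ there are substitutions $\tau,\tau'$ with $\tau(w)=wg$ and $\tau'(w)=gw$.
\end{lemma}
\begin{proof}
Suppose that $b_{1}$, say, has exponent sum $e\neq 0$ in $w$, and write $w[r]$ for $w(r,b_{2},\dots,b_{n})$.
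Let $F$ be the free nilpotent group of class $c$ on $u,b_{1},\dots,b_{n}$, and let $\bar F$ be its rational Mal'cev completion \cite[\S17]{KM79}.
For $x\in\Z$ put $v=wu^{x}$ and define in $\bar F$
\[
r_{1}=b_{1},\qquad \delta_{i}=w[r_{i}]^{-1}v,\qquad r_{i+1}=r_{i}\delta_{i}^{1/e}.
\]
If $\delta_{i}\in\gamma_{i}(\bar F)$, then $\delta_{i}^{1/e}$ is central modulo $\gamma_{i+1}(\bar F)$, so $w[r_{i+1}]\equiv w[r_{i}]\delta_{i}=v$ modulo that subgroup.
By induction $r=r_{c+1}$ satisfies $w[r]=v$.

Products and rational powers are polynomial in Mal'cev coordinates.
Therefore the coordinates of $r$ are rational polynomials in $x$, and $r=b_{1}$ for $x=0$.
Taking for $x$ a common denominator $M$ of the coefficients, we obtain $r\in F$.
In the abelianization of $F$ we have $r=b_{1}u^{M/e}$.
Replacing $u$ by $h\in G$, we see that $b_{1}\mapsto r$ defines a substitution that sends $w$ to $wh^{M}$.
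The elements $g$ for which $\tau$ exists form a subgroup, so they include $G^{(M)}$.
For $\tau'$ use $v=u^{x}w$, and take a common multiple of the two values of $M$.
\end{proof}

\subsection{Means}
A bounded function $\psi$ on a countable amenable group \emph{has a mean} if all invariant means take the same value on it.
This value is denoted by $\M\psi=\M_{g}\psi(g)$.
It is the limit of the averages along any asymptotically left invariant sequence of probability measures.
On a product group it can be computed as an iterated mean in either order, because iterated invariant means are invariant.

Pointwise products of homomorphisms into a nilpotent group and of their inverses are polynomial maps \cite[\S2]{ZK14}.
Hence the following is a special case of the extension of Walsh's theorem \cite{Wal12} to amenable groups.

\begin{theorem}[Zorin-Kranich \cite{ZK16}]
\label{thm:walsh}
Let $G$ act on a probability space $(X,\mu)$ preserving the measure, let $\Gamma$ be a countable amenable group, and let $p_{j}\colon\Gamma\to G$ be finitely many maps of the above form.
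Then $\gamma\mapsto\int\prod_{j}f_{j}(p_{j}(\gamma)x)\,d\mu(x)$ has a mean for all $f_{j}\in L^{\infty}(\mu)$.
\end{theorem}

We call $G$ \emph{almost divisible} if $G/[G,G]G^{(p)}$ is finite for every prime $p$.
In this case $G/G^{(M)}$ is finite for every $M$, being a nilpotent group with finite abelianization.

\begin{lemma}
\label{lem:dom}
Let $G$ be almost divisible and $w\in F_{n}$ non-degenerate.
There is a constant $C_{w}$ such that $\M(\psi\circ w)\leq C_{w}\M\psi$ whenever $\psi\geq 0$ is a function on $G$ for which both means exist.
\end{lemma}
\begin{proof}
Push a substitution invariant mean on $G^{n}$ forward by $w$.
By Lemma~\ref{lem:root} the result is invariant under left translation by $G^{(M)}$.
The average of its translates over $G/G^{(M)}$ is an invariant mean on $G$, so we can take $C_{w}=[G:G^{(M)}]$.
\end{proof}

\section{Nilspace systems}
Here we show that word maps are equidistributed along every orbit in a nilspace.

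\subsection{Nilspaces}
We refer to \cite{ACS10,Can17} for the theory of compact nilspaces.
An $s$-step nilspace is a compact metric space $Z$ with closed sets of cubes $C^{d}(Z)\subset Z^{\{0,1\}^{d}}$ subject to certain axioms.
A $0$-step nilspace is a point, constant tuples are cubes, and we use the following two properties.
\begin{enumerate}
\item[(N1)] Each vertex of an $(s+1)$-cube is determined by the other vertices.
\item[(N2)] If $s\geq1$, then a compact abelian group $K$ acts freely on $Z$, and $Z'=Z/K$ with the projected cubes is an $(s-1)$-step nilspace. The cubes over a given cube of $Z'$ form one orbit under the group of $K$-valued tuples whose alternating sum on every $(s+1)$-dimensional face vanishes.
\end{enumerate}
A \emph{morphism} is a map that sends cubes to cubes.
A \emph{nilspace system} is an action of a nilpotent group $G$ on $Z$ by homeomorphisms such that $C^{d}(G)\cdot C^{d}(Z)\subset C^{d}(Z)$ for all $d$.
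Such an action commutes with $K$.
Finite products of nilspace systems are nilspace systems, and so is every finite quotient group of $G$, the step being at most the class of $G$.

\subsection{Unique ergodicity}
The \emph{dynamical $d$-cubes} of a topological $\Gamma$-system $Y$ are the points in the closure of $\{(q_{\omega}y)_{\omega} : q\in C^{d}(\Gamma),\,y\in Y\}$.
If $Y$ is minimal and distal, and these cubes satisfy (N1), then they make $Y$ an $s$-step nilspace system \cite[\S7]{GGY18}.

Unique ergodicity of systems of finite order is also the route taken for abelian groups in \cite{AJS26}.
We need it for nilpotent groups and give a proof, whose last step is Furstenberg's criterion \cite{Fur61}.

\begin{theorem}
\label{thm:ue}
Let $\Gamma$ be a countable nilpotent group and $Y$ a minimal distal metric $\Gamma$-system whose dynamical cubes satisfy \textup{(N1)} for some $s$.
Then $Y$ is uniquely ergodic.
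\end{theorem}
\begin{proof}
We use induction on $s$, for all groups at once.
For $s=0$ the space is a point.
Let $s\geq 1$ and let $Y'=Y/K$ be as in (N2).
By the induction hypothesis $Y'$ has a unique invariant measure $m'$.
Let $m$ be its $K$-invariant lift to $Y$.
We claim that $m$ is ergodic.

The space $Q=C^{s+1}(Y')$ is a distal orbit closure for the group $H=C^{s+1}(\Gamma)$, hence minimal.
A dynamical $s$-cube of $(Q,H)$ projects in each coordinate to a dynamical $s$-cube of $Y'$.
So the induction hypothesis applies to $(Q,H)$ as well.
Distal extensions of minimal metric systems admit relatively invariant measures \cite{Gla75}.
For the projection $Q\to Y'$ to the vertex $0$ this means that there is a continuous $H$-equivariant family of probability measures $\nu_{y'}$ on the fibers.
The measure $\nu=\int\nu_{y'}\,dm'(y')$ is $H$-invariant and therefore ergodic.
For $\omega\neq 0$ and $\gamma\in\Gamma$ there is $q\in H$ with $q_{0}=1$ and $q_{\omega}=\gamma$.
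Thus the marginal of every $\nu_{y'}$ at the vertex $\omega$ is $\Gamma$-invariant, and equals $m'$.

Suppose that $m$ is not ergodic.
Fourier expansion along $K$ produces a character $\chi\neq 1$ and an almost everywhere invariant Borel function $\psi$ with $\abs{\psi}=1$ and $\psi(ay)=\chi(a)\psi(y)$ for $a\in K$.
For any Borel function $\phi$ with this vertical character and $\abs{\phi}\leq 1$ put
\[
D\phi(y)=\int\prod_{\omega\neq 0}\mathcal{C}^{\abs{\omega}}\phi(y_{\omega})\,d\nu_{Ky}.
\]
Here $\mathcal{C}$ is complex conjugation, and $(y_{\omega})$ is any cube of $Y$ with $y_{0}=y$ that lies over the variable of integration.
By (N2) the integrand does not depend on this choice.
If $\phi$ is continuous, then so is $D\phi$.
By the description of the marginals,
\[
\sup_{y}\abs{D\phi(y)-D\psi(y)}\leq 2^{s+1}\norm{\phi-\psi}_{L^{1}(m)}.
\]
Approximating $\psi$ by continuous $\phi$ we find that $D\psi$ is continuous.

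The full product $\prod_{\omega}\mathcal{C}^{\abs{\omega}}\psi(y_{\omega})$ descends to an $H$-invariant function on $(Q,\nu)$, so it is almost everywhere a constant $\kappa$ of modulus one.
Hence $\psi=\kappa\overline{D\psi}$ almost everywhere.
Since $m$ has full support, $\kappa\overline{D\psi}$ is a continuous invariant function.
It is constant by minimality, contradicting $\chi\neq 1$.

Finally, if $\mu$ is any invariant measure on $Y$, then $\int_{K}a_{*}\mu\,da=m$.
Ergodicity of $m$ forces $a_{*}\mu=m$ for almost every $a$, so $\mu=m$.
\end{proof}

A \emph{nilfunction} on a countable nilpotent group $\Gamma$ is a uniform limit of functions $f\circ\varphi$, where $\varphi$ is a morphism from $\Gamma$ to a nilspace and $f$ is continuous.

\begin{corollary}
\label{cor:nilfunction}
Nilspace systems are distal, and every nilfunction has a mean.
\end{corollary}
\begin{proof}
Let $Z$ be an $s$-step nilspace.
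The morphisms $\Gamma\to Z$ form a compact subset of $Z^{\Gamma}$, on which $\Gamma$ acts by $(\gamma\varphi)(h)=\varphi(h\gamma)$.
We show by induction on $s$ that this action is distal.
Two proximal morphisms have the same projection to $Z'$, so they differ by a map $P\colon\Gamma\to K$.
Some sequence of right translates of $P$ tends to $0$ pointwise.
Put $\partial_{h}P(g)=P(hg)-P(g)$.
By (N2) all $(s+1)$-fold differences of $P$ vanish.
If $P\neq 0$, then a non-zero iterated difference of maximal order is a constant.
This constant is unchanged by right translation of $P$, a contradiction.

A nilspace system embeds into this system by $z\mapsto(h\mapsto hz)$, so it is distal.
The orbit closure of a morphism $\varphi$ is minimal and distal.
Evaluation at any $h\in\Gamma$ sends its dynamical cubes to cubes of $Z$, so they satisfy (N1).
By Theorem~\ref{thm:ue} the orbit closure is uniquely ergodic, and hence $f(\varphi(\gamma))=f((\gamma\varphi)(1))$ has a mean.
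\end{proof}

\section{Characteristic factors for word averages}
In this section $G$ is a countable nilpotent group of class at most $c$ that acts on a standard probability space $(X,\mu)$ preserving the measure.

\subsection{Host--Kra factors}
For $f\in L^{\infty}(\mu)$ put
\[
\norm{f}_{d}^{2^{d}}=\M_{q\in C^{d}(G)}\int\prod_{\omega\in\{0,1\}^{d}}f(q_{\omega}x)\,d\mu(x).
\]
The mean exists by Theorem~\ref{thm:walsh}.
Computing it as an iterated mean by \eqref{eq:cube} and the mean ergodic theorem, one recovers the recursive definition of the Host--Kra seminorms of a filtered group action in \cite[\S5]{CS23}.
The following result extends the structure theorem of Host and Kra \cite{HK05}.

\begin{theorem}[Candela and Szegedy {\cite[\S3, \S5]{CS23}}]
\label{thm:CS}
Suppose that $X$ is ergodic and $s\geq 1$.
Then
\begin{equation}
\label{eq:GCS}
\abs[\Big]{\M_{q\in C^{s+1}(G)}\int\prod_{\omega}f_{\omega}(q_{\omega}x)\,d\mu(x)}\leq\prod_{\omega}\norm{f_{\omega}}_{s+1}.
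\end{equation}
Moreover, $X$ has a factor $Z_{s}(X)$, isomorphic to an $s$-step nilspace system with an invariant measure, such that $\norm{f}_{s+1}=0$ if and only if $\E(f|Z_{s}(X))=0$.
\end{theorem}

\begin{lemma}
\label{lem:join}
Suppose that $X$ is ergodic and $\E(f|Z_{s}(X))=0$.
Let $W$ be an $s$-step nilspace system, $\lambda$ an invariant measure on $X\times W$ with first marginal $\mu$, and $\psi$ a bounded Borel function on $W$.
Then $\int f\otimes\psi\,d\lambda=0$.
If $\lambda$ is ergodic, then also $\norm{f\otimes\psi}_{s+1}=0$.
\end{lemma}
\begin{proof}
By ergodic decomposition we may assume that $\lambda$ is ergodic.
Let $\psi$ be continuous.
By (N1) and the Stone--Weierstrass theorem, $\psi(w_{0})$ is a uniform limit on $C^{s+1}(W)$ of sums of products $\prod_{\omega\neq0}\psi_{\omega}(w_{\omega})$.
Hence \eqref{eq:GCS} shows that $\psi$ is orthogonal to every $h\in L^{\infty}(\lambda)$ with $\norm{h}_{s+1}=0$.
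Thus the whole coordinate $W$ is measurable with respect to $Z_{s}(X\times W)$.
The seminorm of $f$ is the same in $X$ and in $X\times W$, so $f$ is orthogonal to this factor, and then so is $f\otimes\psi$.
\end{proof}

\subsection{PET induction}
Let $\Gamma_{\bullet}$ be a filtration on a countable group.
For a probability measure $\nu$ on $C^{m}(\Gamma_{\bullet})$ let $\nu^{[1]}$ be the law of a pair $(q,q')$ of samples of $\nu$ that lie in the same coset of $H=C^{m}(\Gamma_{\bullet+1})$ and are conditionally independent given this coset.
By \eqref{eq:cube} this is a measure on $C^{m+1}(\Gamma_{\bullet})$.
Iterating, we obtain $\nu^{[d]}$.

If $\nu_{N}$ is asymptotically left invariant, then so is $\nu_{N}^{[1]}$.
Indeed, $C^{m+1}(\Gamma_{\bullet})$ is generated by the pairs $(q,q)$ and $(1,h)$ with $h\in H$, and in total variation
\[
\norm{(1,h)\nu^{[1]}-\nu^{[1]}}=\norm{h\nu-\nu},
\qquad
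\norm{(q,q)\nu^{[1]}-\nu^{[1]}}\leq 3\norm{q\nu-\nu}.
\]

Let $T$ be the group of substitutions of $G[n]$, equipped with any filtration $T_{\bullet}$, and let $\mathfrak{m}$ be a $T$-invariant mean on $G^{n}$.
On the algebra of bounded maps $R\colon G^{n}\to L^{\infty}(\mu)$ define
\[
\langle R\rangle=\mathfrak{m}_{b}\int R(b)\,d\mu,
\qquad
(\tau R)(b)=R(b\circ\tau).
\]
This action of $T$ preserves the positive functional $\langle\cdot\rangle$ and fixes $L^{\infty}(\mu)$, which we identify with the constant maps.
We can therefore run Bergelson's PET induction \cite{Ber87} in $T$ without moving the functions in $L^{\infty}(\mu)$.

\begin{lemma}
\label{lem:PET}
Let $(P_{j})_{j}$ be a finite family in $\calP^{m}_{0}$.
For all sufficiently large $d$, depending only on this family,
\[
\abs[\Big]{\E_{q\sim\nu}\Big\langle\phi(q)\prod_{j}P_{j}(q)R_{j}\Big\rangle}^{2^{d}}
\leq
\E_{q\sim\nu^{[d]}}\int\prod_{\omega\in\{0,1\}^{d}}\phi(q(\cdot,\omega))\,d\mu
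\]
for every $\nu$, every $\phi\colon C^{m}(\Gamma_{\bullet})\to L^{\infty}(\mu)$ bounded by $1$, and all $R_{j}$ bounded by $1$.
\end{lemma}
\begin{proof}
Conditioning on the coset of $H$ and applying the Cauchy--Schwarz inequality, we obtain for $\abs{R}\leq 1$ and any bounded family $V_{q}$
\begin{equation}
\label{eq:vdC}
\abs{\E_{q\sim\nu}\langle RV_{q}\rangle}^{2}\leq\E_{(q,q')\sim\nu^{[1]}}\langle V_{q}V_{q'}\rangle.
\end{equation}
If all $P_{j}$ are trivial, then $d$ applications of \eqref{eq:vdC} prove the claim for every $d\geq1$.

Otherwise we induct on the weight vector.
Choose a non-trivial $P_{*}$ of maximal level and apply $P_{*}(q)^{-1}$ inside the brackets.
This leaves $\phi(q)$ unchanged and replaces $P_{j}$ by $P_{*}^{-1}P_{j}$.
Collect in $R$ the factors for which the new map is trivial, and apply \eqref{eq:vdC}.
The right-hand side is an expression of the original form on $C^{m+1}(\Gamma_{\bullet})$, with $\phi(q)\phi(q')$ in place of $\phi$.
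Its weight vector is smaller by Lemma~\ref{lem:weight}.
\end{proof}

\subsection{Averages along words}
In the next theorem the variables range over the whole group.
For seminorm estimates for one-parameter polynomial averages in $2$-step nilpotent groups see \cite{KKS26}.

\begin{theorem}
\label{thm:char}
Let $G$ be almost divisible and let $w_{0},\dots,w_{r}\in F_{n}$ have distinct images in $\Z^{n}$.
For every sufficiently large $s$, every ergodic system $X$, and all $f_{j}\in L^{\infty}(\mu)$, the quantity
\[
\Lambda=\M_{b\in G^{n}}\int\prod_{j=0}^{r}f_{j}(w_{j}(b)x)\,d\mu(x)
\]
vanishes as soon as $\E(f_{j}|Z_{s}(X))=0$ for some $j$.
\end{theorem}
\begin{proof}
We may assume that this index is $0$ and that all $\abs{f_{j}}\leq 1$.
Replacing $x$ by $w_{0}(b)^{-1}x$ we may also assume that $w_{0}=1$, so that the other words are non-degenerate.
Choose $M$ as in Lemma~\ref{lem:root} for all of them, put $G'=G^{(M)}$, and consider the group
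\[
\Gamma=\{(g,\tau_{1},\dots,\tau_{r})\in G'\times T^{r} : \tau_{j}(w_{j})=w_{j}g \text{ for } 1\leq j\leq r\}.
\]
It projects onto $G'$.
Use the filtrations $T_{0}=T$, $T_{i}=\gamma_{\lceil i/c\rceil}(T)$, and $\Gamma_{i}=\Gamma\cap(G_{i}\times T_{i}^{r})$.
Since $T_{i}=T$ for $i\leq c$, each $\Gamma_{i}$ projects onto $G'\cap G_{i}$.
The coordinate maps $\Gamma\to T$ are homomorphisms that respect the filtrations, so they lie in $\calP^{0}_{0}$.

Put $R_{j}(b)=f_{j}\circ w_{j}(b)$.
Replacing $x$ by $gx$ we see that
\[
\Lambda=\Big\langle(f_{0}\circ g)\prod_{j=1}^{r}\tau_{j}R_{j}\Big\rangle
\quad\text{for every }(g,\tau_{1},\dots,\tau_{r})\in\Gamma.
\]
Average this identity along a F\o{}lner sequence in $\Gamma$ and apply Lemma~\ref{lem:PET} with $d=s+1>c$.
The resulting measures on $C^{d}(\Gamma_{\bullet})$ project to an asymptotically invariant sequence on $Q'=C^{d}(G'\cap G_{\bullet})$.
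By Theorem~\ref{thm:walsh} we obtain
\[
\abs{\Lambda}^{2^{d}}\leq L:=\M_{q\in Q'}\int\prod_{\omega}f_{0}(q_{\omega}x)\,d\mu(x).
\]

It remains to pass from $Q'$ to the group $Q=C^{d}(G)$, in which it has finite index.
Consider $X\times G/G'$ with the product measure, and let $\psi$ be the indicator function of the identity coset.
Only those $q\in Q$ whose vertices are all congruent modulo $G'$ contribute to the seminorm of $f_{0}\otimes\psi$.
They form $[G:G']$ right translates of $Q'$ by constant cubes, and on them the integral over $G/G'$ equals $1/[G:G']$.
Hence
\[
\norm{f_{0}\otimes\psi}_{d}^{2^{d}}=L/[Q:Q'].
\]
The left-hand side vanishes by Lemma~\ref{lem:join}, applied to each of the finitely many ergodic components.
\end{proof}

\section{Recurrence for progressions}
Let $G$ be a countable almost divisible nilpotent group of class at most $c$, let $Z$ be a nilspace system, and fix $o\in Z$.
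By Theorem~\ref{thm:ue} and Corollary~\ref{cor:nilfunction} the orbit closure of $o$ carries a unique invariant measure $m$.

Let $F$ be the free nilpotent group of class $c$ on two letters $u,b$.
Since cubes form a group, each map $(u,b)\mapsto w(u,b)o$ with $w\in F$ is a morphism $G^{2}\to Z$.
By Corollary~\ref{cor:nilfunction} the formula
\[
\int\Psi\,d\xi=\M_{(u,b)\in G^{2}}\Psi\big((w(u,b)o)_{w\in F}\big),
\qquad\Psi\in C(Z^{F}),
\]
defines a probability measure $\xi$ on $Z^{F}$.
We write points of this space as $z=(z_{w})_{w\in F}$.
An endomorphism $\alpha$ of $F$ acts on them by $z\mapsto z\circ\alpha=(z_{\alpha(w)})_{w}$.

\begin{lemma}
\label{lem:xi}
The measure $\xi$ has the following properties.
\begin{enumerate}
\item The law of $z_{u}$ is $m$, and the law of $z_{w}$ is at most $C_{w}m$ for non-degenerate $w$.
\item It is invariant under the automorphisms that fix $u$ and send $b$ into $b\langle u\rangle[F,F]$, and likewise with the two letters interchanged.
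\item If $n\geq 1$ and $\alpha$ sends $(u,b)$ to $(u^{n}b,b)$ or to $(u,b^{n})$, then the law of $z\circ\alpha$ is absolutely continuous with respect to $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the uniqueness of $m$ and Lemma~\ref{lem:dom}.
For (2) compute the mean as an iterated mean, with a substitution invariant inner mean over $b$.
For each fixed $u\in G$ the automorphism acts on $b$ by a substitution.
For (3) let $\Psi\geq 0$ be continuous, and let $\psi(u,b)$ be the nilfunction in the definition of $\int\Psi\,d\xi$.
For fixed $b$, Lemma~\ref{lem:dom} and right invariance give $\M_{u}\psi(u^{n}b,b)\leq C\M_{u}\psi(u,b)$, where $C$ depends only on $n$ and $G$.
Now take the mean over $b$.
The second endomorphism is treated in the same way with $u$ fixed.
\end{proof}

We use the following case of the nilpotent Szemer\'edi theorem.
It is also contained in \cite[Theorem 1.1]{ZK14}.

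\begin{theorem}[Leibman \cite{Lei98}]
\label{thm:SZ}
Suppose that automorphisms $S_{1},\dots,S_{k}$ of a probability space generate a nilpotent group, and that $B$ has positive measure.
Then $B\cap S_{1}^{-n}B\cap\dots\cap S_{k}^{-n}B$ has positive measure for some $n\geq 1$.
\end{theorem}

\begin{proposition}
\label{prop:pos}
Let $h,h_{1},\dots,h_{k}$ be non-negative bounded Borel functions on $Z$.
\begin{enumerate}
\item If $\int h\,dm>0$, then $\int\prod_{j=1}^{k}h(z_{ub^{j}})\,d\xi>0$.
\item If $\int\prod_{j=1}^{k}h_{j}(z_{b^{j}})\,d\xi>0$, then $\int\prod_{j=1}^{k}h_{j}(z_{b^{j}})h_{j}(z_{ub^{j-1}})\,d\xi>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1) apply Theorem~\ref{thm:SZ} to the set $\{h(z_{u})>0\}$ and the first $k$ powers of the automorphism $(u,b)\mapsto(ub,b)$, which preserves $\xi$.
We obtain $n\geq1$ such that, with positive probability, $h(z_{ub^{jn}})>0$ for all $j$.
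Conclude by Lemma~\ref{lem:xi}(3) for $(u,b)\mapsto(u,b^{n})$.

For (2) regard $F$ as the group of words in the letter $b$ with constants in $\langle u\rangle\cong\Z$.
Lemma~\ref{lem:root} provides $M\geq1$ and substitutions $\tau_{1},\dots,\tau_{k}$ with $\tau_{j}(b^{j})=u^{M}b^{j}$, so that
\[
\tau_{j}^{n}(b^{j})=u^{Mn}b^{j}\quad\text{for all }n.
\]
They generate a nilpotent group by Lemma~\ref{lem:subst} and preserve $\xi$ by Lemma~\ref{lem:xi}(2).
Apply Theorem~\ref{thm:SZ} to the set on which all $h_{j}(z_{b^{j}})$ are positive.
We obtain $n\geq 1$ such that, with positive probability,
\[
h_{j}(z_{b^{j}})>0\quad\text{and}\quad h_{j}(z_{u^{Mn}b^{j}})>0\quad\text{for all }j.
\]
The endomorphism $(u,b)\mapsto(u^{Mn}b,b)$ fixes $b^{j}$ and sends $ub^{j-1}$ to $u^{Mn}b^{j}$.
Conclude by Lemma~\ref{lem:xi}(3) again.
\end{proof}

\section{Finite products in dense sets}
Until \S\ref{sec:obstruction} we fix a countably infinite almost divisible nilpotent group $G$, a set $A\subset G$ of positive upper density, and $k\geq1$.
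Choose $s$ so large that Theorem~\ref{thm:char} applies both to the words $b^{j}$, $0\leq j<k$, and to the words $b^{j},ub^{j}$, $0\leq j<k$.

\subsection{Correspondence principle}
The device by which the factor map is made continuous in the next lemma is due to Host and Kra \cite{HK09}.

\begin{lemma}
\label{lem:corr}
There are a compact metric $G$-system $X$, an ergodic measure $\mu$, a point $a\in X$, an open set $E\subset X$, and a F\o{}lner sequence $\Phi_{N}$ with the following properties.
\begin{enumerate}
\item $\mu(E)>0$ and $A=\{g : ga\in E\}$.
\item $\E_{g\in\Phi_{N}}\delta_{ga}\to\mu$ weakly.
\item The factor $Z_{s}(X)$ is given by a continuous equivariant map $\pi$ from $X$ to an $s$-step nilspace system $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ act on $\{0,1\}^{G}$ by $(gx)(h)=x(hg)$.
Let $X_{0}$ be the orbit closure of $1_{A}$ and $E_{0}=\{x\in X_{0} : x(1)=1\}$.
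By the density assumption some invariant measure on $X_{0}$, and hence some ergodic one $\mu_{0}$, charges $E_{0}$.
Let $Z$ be its factor from Theorem~\ref{thm:CS}.
Put $X=X_{0}\times Z$ and $E=E_{0}\times Z$, let $\mu$ be the graph joining, and let $\pi$ be the second projection.

By the mean ergodic theorem some point $(x,z)$ is generic for $\mu$ along some F\o{}lner sequence $\Psi_{N}$.
Choose an element $p$ of the enveloping semigroup of $X$ that maps $1_{A}$ to $x$ in the first coordinate.
Since $Z$ is distal, $p$ acts on it bijectively, so $po=z$ for some $o\in Z$.
Thus $(x,z)$ lies in the orbit closure of $a=(1_{A},o)$.
If $g_{N}a\to(x,z)$ quickly enough, then (2) holds with $\Phi_{N}=\Psi_{N}g_{N}$.
\end{proof}

Put $o=\pi(a)$ and let $m$ and $\xi$ be as in the previous section.
By (2) we have $\pi_{*}\mu=m$.
Disintegrate $\mu=\int\mu_{z}\,dm(z)$ and write $\tilde f(z)=\int f\,d\mu_{z}$.
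On $X^{k+1}$, with coordinates $x_{0},\dots,x_{k}$, define
\[
\sigma=\int\delta_{a}\otimes\mu_{z_{b}}\otimes\mu_{z_{b^{2}}}\otimes\dots\otimes\mu_{z_{b^{k}}}\,d\xi(z).
\]
By Lemma~\ref{lem:xi}(1) this is well defined, and the laws of $x_{1},\dots,x_{k}$ are at most $C\mu$.

\subsection{Lifting recurrence from the nilspace factor}
We use two remarks about weak limits.
First, suppose that probability measures on a finite product converge weakly, and that some of their marginals are bounded by a fixed finite measure.
By $L^{1}$ approximation, the convergence extends to products of functions that are bounded and Borel in those coordinates and continuous in the others.
Second, computing $\xi$ as an iterated mean, we see that for $z\sim\xi$ and $g$ uniform in $\Phi_{N}$
\begin{equation}
\label{eq:law}
\text{the law of }(z_{b^{j}},gz_{b^{j}})_{j=0}^{k}\text{ converges to the law of }(z_{b^{j}},z_{ub^{j}})_{j=0}^{k}.
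\end{equation}

Let $\lambda_{N}$ be the law of
\[
(x_{1},\dots,x_{k};\,gx_{0},\dots,gx_{k-1})\in X^{k}\times X^{k},
\]
where $x\sim\sigma$ and $g$ is uniform in $\Phi_{N}$.
Passing to a subsequence, assume that $\lambda_{N}\to\lambda$ weakly.
All one-dimensional marginals of $\lambda$ are at most $C\mu$.

\begin{proposition}
\label{prop:lift}
For all bounded Borel functions $e_{1},\dots,e_{k},f_{0},\dots,f_{k-1}$ on $X$,
\begin{equation}
\label{eq:lift}
\int\bigotimes_{j=1}^{k}e_{j}\otimes\bigotimes_{j=0}^{k-1}f_{j}\,d\lambda
=\int\prod_{j=1}^{k}\tilde e_{j}(z_{b^{j}})\prod_{j=0}^{k-1}\tilde f_{j}(z_{ub^{j}})\,d\xi(z).
\end{equation}
\end{proposition}
\begin{proof}
Let $\rho$ be the marginal of $\lambda$ on the second copy of $X^{k}$.
We begin by showing that
\begin{equation}
\label{eq:rho}
\int\bigotimes_{j=0}^{k-1}f_{j}\,d\rho=\M_{b}\int\prod_{j=0}^{k-1}f_{j}(b^{j}x)\,d\mu(x).
\end{equation}
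By $L^{1}$ approximation we may take the $f_{j}$ continuous.
The left-hand side is then the limit of
\[
\E_{g\in\Phi_{N}}f_{0}(ga)\int\prod_{j=1}^{k-1}\tilde f_{j}(gz_{b^{j}})\,d\xi(z).
\]
Along a subsequence the law of $(ga,gz_{b},\dots,gz_{b^{k-1}})$ converges to an invariant measure on $X\times Z^{k-1}$ with first marginal $\mu$.
By our first remark the above limit is the integral of $f_{0}\otimes\tilde f_{1}\otimes\dots\otimes\tilde f_{k-1}$ against this measure.
By Lemma~\ref{lem:join} we may replace $f_{0}$ by $\tilde f_{0}\circ\pi$.
Since $\pi$ is continuous, \eqref{eq:law} identifies the result as
\[
\int\prod_{j=0}^{k-1}\tilde f_{j}(z_{ub^{j}})\,d\xi
=\int\prod_{j=0}^{k-1}\tilde f_{j}(z_{b^{j}u})\,d\xi
=\M_{b}\int_{Z}\prod_{j=0}^{k-1}\tilde f_{j}(b^{j}y)\,dm(y).
\]
The first equality is invariance of $\xi$ under $b\mapsto u^{-1}bu$.
The second holds for continuous functions by taking the mean over $u$ first, and in general by $L^{1}$ approximation.
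Theorem~\ref{thm:char} now gives \eqref{eq:rho}.

The measure $\lambda$ is invariant under the action of $G$ that is trivial on the first copy of $X^{k}$ and diagonal on the second.
By the mean ergodic theorem, the left-hand side of \eqref{eq:lift} is unchanged if $f=\bigotimes_{j}f_{j}$ is replaced by its projection $Pf$ onto the invariant functions in $L^{2}(\rho)$.
By \eqref{eq:rho},
\[
\norm{Pf}_{L^{2}(\rho)}^{2}=\M_{u}\int f\cdot(f\circ u)\,d\rho
=\M_{u}\M_{b}\int\prod_{j=0}^{k-1}f_{j}(b^{j}x)f_{j}(ub^{j}x)\,d\mu(x).
\]
By Theorems~\ref{thm:walsh} and~\ref{thm:char} this vanishes if some $\tilde f_{j}=0$.
Hence it suffices to prove \eqref{eq:lift} for $f_{j}=\tilde f_{j}\circ\pi$.
By $L^{1}$ approximation we may assume that all $\tilde f_{j}$ and $e_{j}$ are continuous.
The integral against $\lambda_{N}$ then equals
\[
\E_{g\in\Phi_{N}}\int\prod_{j=1}^{k}\tilde e_{j}(z_{b^{j}})\prod_{j=0}^{k-1}\tilde f_{j}(gz_{b^{j}})\,d\xi(z),
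\]
and our two remarks complete the proof.
\end{proof}

In the terminology of \cite{KMRR25b}, the next statement says that $\sigma$ is progressive.

\begin{corollary}
\label{cor:prog}
Let $U_{1},\dots,U_{k}\subset X$ be open sets with $\sigma(X\times U_{1}\times\dots\times U_{k})>0$, and put $U_{k+1}=X$.
Then there are infinitely many $g\in G$ such that $ga\in U_{1}$ and
\[
\sigma\Big(X\times\prod_{j=1}^{k}(U_{j}\cap g^{-1}U_{j+1})\Big)>0.
\]
\end{corollary}
\begin{proof}
Let $U=U_{1}\times\dots\times U_{k}$ and $h_{j}(z)=\mu_{z}(U_{j})$.
The hypothesis is that of Proposition~\ref{prop:pos}(2).
By \eqref{eq:lift} the conclusion of that proposition reads $\lambda(U\times U)>0$.
Since $U\times U$ is open, $\liminf_{N}\lambda_{N}(U\times U)>0$.
Thus the elements $g$ with the two required properties have positive lower density along $\Phi_{N}$, and there are infinitely many of them because $G$ is infinite.
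\end{proof}

\subsection{Construction of the sequence}
\begin{theorem}
\label{thm:FP}
Every countably infinite almost divisible nilpotent group has the finite products property of every order.
\end{theorem}
\begin{proof}
Let $h(z)=\mu_{z}(E)$.
By \eqref{eq:law} and Proposition~\ref{prop:pos}(1),
\[
\lim_{N}\E_{t\in\Phi_{N}}\sigma\big(X\times(t^{-1}E)^{k}\big)=\int\prod_{j=1}^{k}h(z_{ub^{j}})\,d\xi>0.
\]
Fix $t$ for which the measure on the left is positive.
Put $U^{0}_{j}=t^{-1}E$ for $1\leq j\leq k$, and $U^{i}_{k+1}=X$ for all $i$.
Corollary~\ref{cor:prog} allows us to choose distinct $b_{1},b_{2},\dots$ successively so that $b_{i}a\in U_{1}^{i-1}$ and the open sets
\[
U^{i}_{j}=U^{i-1}_{j}\cap b_{i}^{-1}U^{i-1}_{j+1},\qquad 1\leq j\leq k,
\]
again satisfy its hypothesis.
For $i'>i$ we have $b_{i}U_{j}^{i'-1}\subset b_{i}U_{j}^{i}\subset U_{j+1}^{i-1}$.
By induction on $j\leq k$ it follows that
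\[
b_{i_{1}}\cdots b_{i_{j}}a\in U_{j}^{i_{1}-1}\subset t^{-1}E
\quad\text{whenever } i_{1}<\dots<i_{j}.
\]
In view of Lemma~\ref{lem:corr}(1) this is \eqref{eq:FP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Let $G_{0}$ be a nilpotent subgroup of finite index.
It is finitely generated, hence almost divisible.
If $A$ has positive upper density along $\Phi_{N}$, then so does $A\cap t_{0}G_{0}$ for some $t_{0}$.
By asymptotic left invariance, $t_{0}^{-1}A\cap G_{0}$ has positive upper density along $\Phi_{N}\cap G_{0}$, which is a F\o{}lner sequence in $G_{0}$.
Apply Theorem~\ref{thm:FP} to this set.
\end{proof}

\subsection{Obstructions}
\label{sec:obstruction}
The following construction is modeled on the examples of Straus and of Ackelsberg \cite{Ack26}.

\begin{lemma}
\label{lem:obstruction}
Let $G$ be a countably infinite amenable group and $\iota\colon G\to K$ a homomorphism with dense image into a compact metric group.
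If $S=\{\theta^{k} : \theta\in K\}$ has Haar measure zero, then $G$ does not have the finite products property of order $k$.
\end{lemma}
\begin{proof}
Choose a compact set $D\subset K\setminus\bigcup_{t\in G}\iota(t)S$ of measure greater than $1/2$, and let $D_{n}$ be its open $1/n$-neighborhood.
The image of any F\o{}lner sequence is equidistributed in $K$.
Hence there is a F\o{}lner sequence $\Phi_{n}$ such that $A_{n}=\Phi_{n}\cap\iota^{-1}(D_{n})$ contains at least half of $\Phi_{n}$.
The set $A=\bigcup_{n}A_{n}$ has positive upper density.
Since each $A_{n}$ is finite, the image of any sequence of distinct elements of $A$ accumulates only in $D$.

Suppose that \eqref{eq:FP} holds.
Passing to a subsequence, assume that $\iota(b_{i})\to\theta$.
By varying the last index we can choose distinct elements $tb_{i_{1}}\cdots b_{i_{k}}$ of $A$ with $i_{1}\to\infty$.
Their images converge to $\iota(t)\theta^{k}\notin D$, a contradiction.
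\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency is Theorem~\ref{thm:FP}.
If $G/[G,G]G^{(p)}$ is infinite, then it embeds densely into $(\Z/p\Z)^{\mathbb{N}}$, where the only $p$-th power is the identity.
Apply Lemma~\ref{lem:obstruction} with $k=p$.
\end{proof}

In a solvable group the same obstruction can arise without any torsion and in spite of finite generation.

\begin{corollary}
\label{cor:sol}
Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
The torsion-free polycyclic group $\Z^{2}\rtimes_{B}\Z$ does not have the finite products property of order $2$.
\end{corollary}
\begin{proof}
The group is dense in $K=\hat\Z^{2}\rtimes_{B}\hat\Z$, where $\hat\Z$ denotes the profinite integers.
In $K$ we have $(v,n)^{2}=((I+B^{n})v,2n)$.
Doubling on $\hat\Z$ is injective and preserves null sets.
By Lemma~\ref{lem:obstruction} and Fubini's theorem it therefore suffices to show that $(I+B^{n})\hat\Z^{2}$ is null for almost every $n\in\hat\Z$.

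Almost every $n$ has a finite $2$-adic valuation $e$ and, by the second Borel--Cantelli lemma, is divisible by infinitely many odd primes $p$.
For such a prime put $l=2^{e}p$.
Then $n$ is a limit of positive odd multiples of $l$, so
\[
(I+B^{n})\hat\Z^{2}\subset(I+B^{l})\hat\Z^{2}.
\]
The subgroup on the right has index $\det(I+B^{l})=2+\operatorname{tr}B^{l}$, which tends to infinity with $p$.
\end{proof}

\end{document}
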